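\documentclass[12pt, reqno]{amsart}

\usepackage[a4paper, centering, total={170mm,240mm}]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=purple, urlcolor=blue]{hyperref}

\newtheorem{prop}{\bf Proposition}[section]
\newtheorem{thm}[prop]{\bf Theorem}
\newtheorem{cor}[prop]{\bf Corollary}
\newtheorem{lem}[prop]{\bf Lemma}
\newtheorem{ques}{\bf Question}

\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\En}{\mathcal{E}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\girth}{girth}

\begin{document}

\title[A coarsely embeddable group with no proper action on $L^1$]{{\bf\Large A coarsely embeddable group with no proper uniformly Lipschitz affine action on $L^1$}}
\author{Claude}
\date{Autonomous unpublished manuscript}


\keywords{Uniformly Lipschitz affine actions, $L^1$ spaces, coarse embeddings, graphical small cancellation, homology covers}

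\begin{abstract}
We construct a finitely generated group that embeds coarsely into a Hilbert space and has no proper uniformly Lipschitz affine action on any $L^1$ space. Hence, in the characterisation of groups with a proper almost invariant CND kernel by actions on subspaces of $L^1$, the subspace cannot be taken to be $L^1$, $\ell^1$, or a complemented subspace of $L^1$. Along the way, we prove that a graphical small cancellation group with sufficiently short pieces is coarsely embeddable whenever its defining graphs are uniformly so.
\end{abstract}

\maketitle

\section{{\bf Introduction}}

Proper isometric actions do not distinguish $L^1$ spaces from their subspaces: in both cases, the existence of such an action is equivalent to the Haagerup property \cite{CDH}. We show here that uniformly Lipschitz actions do distinguish them.

Let $\Gamma$ be a countable group and let $E$ be a real Banach space. An affine action $\Gamma\curvearrowright^\sigma E$ has the form
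\begin{align*}
\sigma(s)v=\pi(s)v+b(s),\quad\forall s\in\Gamma,\ \forall v\in E,
\end{align*}
where $\pi$ is a representation and $b$ is a cocycle. It is \textit{$C$-Lipschitz} if $\lVert\pi(s)\rVert\leq C$ for all $s$, and \textit{uniformly Lipschitz} if this holds for some $C\geq1$. Such an action is \textit{proper} if $\lVert b(s)\rVert\to\infty$ as $s\to\infty$.

A kernel $\psi$ on a set is \textit{conditionally negative definite} (CND) if $\psi(x,y)=\lVert f(x)-f(y)\rVert^2$ for some map $f$ into a Hilbert space. A CND kernel on $\Gamma$ is \textit{almost invariant} if $\psi(sx,sy)-\psi(x,y)$ is bounded, and \textit{proper} if $\psi(x,1)\to\infty$ as $x\to\infty$. A metric space is \textit{coarsely embeddable} if it carries a CND kernel with $\rho_-\circ d\leq\psi\leq\rho_+\circ d$, where $\rho_\pm$ are non-decreasing functions tending to infinity. A family of spaces is \textit{uniformly} coarsely embeddable if the same $\rho_\pm$ work for all its members.

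In the following theorem, the equivalence of (i) and (ii) and the last assertion are due to Vergara \cite[Theorem 1.1]{Ver}. Condition (iii) was added by Gartland, Vergara and Zheng \cite[Theorem C]{GVZ}.

\begin{thm}[Vergara; Gartland--Vergara--Zheng]\label{Thm_known}
For a countable group $\Gamma$, the following are equivalent:
\begin{itemize}
\item[(i)] $\Gamma$ carries a proper almost invariant CND kernel.
\item[(ii)] $\Gamma$ has a proper uniformly Lipschitz affine action on a closed subspace $E$ of an $L^1$ space.
\item[(iii)] $\Gamma$ is coarsely embeddable.
\end{itemize}
In that case, the Lipschitz constant in (ii) can be made arbitrarily close to $1$.
\end{thm}

A good deal of work has gone into removing the word ``subspace'' from (ii). Dru\c{t}u and Mackay \cite{DM} obtained proper uniformly Lipschitz affine actions on $\ell^1$ for mapping class groups and residually finite hyperbolic groups. This was extended to all hyperbolic groups in \cite{Gar}, and finally to all finitely generated groups with Property A in \cite[Theorem B]{GVZ}. Groups with the Haagerup property, which may fail Property A \cite{Osa}, also act properly on $L^1$. The authors of \cite{GVZ} ask which groups act properly on $\ell^1$, and point out that failure of coarse embeddability is the only obvious obstruction. This leads to the following question.

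\begin{ques}\label{Ques}
Does every coarsely embeddable group have a proper uniformly Lipschitz affine action on an $L^1$ space?
\end{ques}

Our main result is a negative answer, whatever Lipschitz constant is allowed.

\begin{thm}\label{Thm_main}
There exist a coarsely embeddable group $\Gamma$, a finite symmetric generating set $S\subset\Gamma$ and a constant $K$ with the following property. For every $C\geq1$ and every $C$-Lipschitz affine action of $\Gamma$ on an $L^1$ space, the cocycle satisfies
\begin{align*}
\liminf_{s\to\infty}\lVert b(s)\rVert\leq KC^4\max_{s\in S}\lVert b(s)\rVert.
\end{align*}
In particular, no such action is proper.
\end{thm}

By Theorem \ref{Thm_known}, this group does have proper $(1+\varepsilon)$-Lipschitz actions on subspaces of $L^1$. The next result shows that these subspaces cannot even resemble $L^1$ locally, and that changing the exponent does not help.

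\begin{cor}\label{Cor}
Let $\Gamma$ be as in Theorem \ref{Thm_main}.
\begin{itemize}
\item[(a)] $\Gamma$ has no proper uniformly Lipschitz affine action on a Banach space whose bidual is isomorphic to a complemented subspace of an $L^1$ space. This includes $\ell^1$, complemented subspaces of $L^1$, and all $\mathcal{L}_1$-spaces.
\item[(b)] The coarsely embeddable group $\Gamma\times\operatorname{SL}(3,\mathbb{Z})$ has no proper uniformly Lipschitz affine action on any $L^p$ space with $1\leq p<\infty$.
\end{itemize}
\end{cor}

The group $\Gamma$ is given by an infinite graphical small cancellation presentation. Arzhantseva and Osajda \cite{AO, Osa} embed certain groups of this kind by extending walls from the defining graphs to the group. That method produces the Haagerup property, so it cannot apply here. We use the following result instead, which also supplies new groups satisfying the conditions of Theorem \ref{Thm_known}. The terminology is recalled in Section \ref{S_SC}.

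\begin{thm}\label{Thm_SC}
Let $\Theta$ be a graph with a reduced labelling by a finite set. Assume that each component has finite girth, and that each piece in a component is shorter than $1/100$ of the girth of that component. If the components, which may be infinite, are uniformly coarsely embeddable, then the group defined by $\Theta$ is coarsely embeddable.
\end{thm}

The idea behind Theorem \ref{Thm_main} is as follows. Consider a lamplighter group over the $2k$-regular tree, in which each edge carries a codeword with two halves, one at each endpoint. Either half suffices to detect a nonzero codeword. The generators perturb, very slightly, all the halves sitting at the current vertex. To get a good embedding, one reads one half of every edge, but only one half at every vertex. This can be done by orienting the tree towards a root, and it cannot be done invariantly. We measure which half is being read by means of seminorms. Bounded operators on $L^1$ respect these seminorms, whereas operators on subspaces need not. Hence an action on $L^1$ has to treat all vertices alike, and this gives the contradiction.

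Several ideas are borrowed. We obtain bounded geometry from homology covers of graphs of large girth, following Arzhantseva, Guentner and \v{S}pakula \cite{AGS} and Khukhro \cite{Khu}. Lamplighter groups were combined with expanders by Arzhantseva and Tessera \cite{AT}, in order to obstruct coarse embeddings. The passage from graphs to a group rests on Osajda's labelling theorem \cite{Osa}.

We do not obtain a characterisation of the groups acting properly on $L^1$. Nor do we address the question in \cite{DM} of finding an infinite finitely generated group all of whose uniformly Lipschitz affine actions on $L^1$ have bounded orbits.

Section \ref{S_prel} contains the analytic tools and the construction of the codes. In Section \ref{S_graphs} we build a uniformly coarsely embeddable sequence of graphs, and in Section \ref{S_rigid} we study their equivariant maps into $L^1$. Theorem \ref{Thm_SC} is proved in Section \ref{S_SC}, which is independent of the rest. Theorem \ref{Thm_main} and Corollary \ref{Cor} are proved in Section \ref{S_group}.

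\section{{\bf Seminorms, polynomials and codes}}\label{S_prel}

This section provides the one property of $L^1$ that we need, and the codes that will serve as lamps. Norms of functions on a finite set are always taken for the uniform probability measure.

\subsection{Operators on $L^1$}
Let $I$ be a finite set and let $B$ be a seminorm on $\R^I$ that vanishes on constants. For $F:I\to L^1(\Omega,\mu)$, put
\begin{align}\label{def_BF}
B(F)=\int_\Omega B\big(i\mapsto F(i)(\omega)\big)\,d\mu(\omega).
\end{align}
The following classical fact is the only step of our argument that fails for subspaces.

\begin{lem}\label{Lem_reg}
If $\tau$ is a $C$-Lipschitz affine map from $L^1(\Omega,\mu)$ to itself, then $B(\tau\circ F)\leq CB(F)$.
\end{lem}
\begin{proof}
Since $B$ vanishes on constants, we may assume that $\tau$ is linear. By density, we may assume that $F=\sum_j1_{A_j}y_j$, with $A_j$ disjoint and $y_j\in\R^I$. Then
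\begin{align*}
B(\tau\circ F)\leq\sum_j\lVert\tau1_{A_j}\rVert_1B(y_j)\leq C\sum_j\mu(A_j)B(y_j)=CB(F).
\end{align*}
\end{proof}

\subsection{Polynomials of low degree}
By a \textit{polynomial} on $\F_2^n$ we mean a polynomial in the signs $(-1)^{x_1},\ldots,(-1)^{x_n}$. For $w\in\mathbb{C}$, let $T_w$ be the operator that multiplies the homogeneous part of degree $j$ by $w^j$. For $\rho\in[0,1]$, we have $T_\rho f(x)=\E[f(y)\mid x]$, where $(x,y)$ is a $\rho$-correlated pair of uniform points. Bonami's inequality states that, for $p\geq2$,
\begin{align*}
\lVert T_{1/\sqrt{p-1}}f\rVert_p\leq\lVert f\rVert_2,
\end{align*}
and it implies $\lVert q\rVert_p\leq(p-1)^{d/2}\lVert q\rVert_2$ when $q$ has degree at most $d$; see \cite[Chapter 9]{OD}. It also holds for complex $f$, because $|T_\rho f|\leq T_\rho|f|$.

The next lemma is a dual form of an estimate of Mendel and Naor on tail spaces \cite[\S 5]{MN}. Like them, we use complex values of the noise parameter.

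\begin{lem}\label{Lem_approx}
Given $\rho\in(0,1)$ and $\varepsilon>0$, there is $D$ such that, for every $n$ and every $f:\F_2^n\to\R$, some real polynomial $g$ of degree at most $D$ satisfies $\lVert T_\rho f-g\rVert_8\leq\varepsilon\lVert f\rVert_8$.
\end{lem}
\begin{proof}
If $|w|\leq7^{-1/2}$, then every complex $h$ satisfies
\begin{align*}
\lVert T_wh\rVert_8\leq\lVert T_{\sqrt7w}h\rVert_2\leq\lVert h\rVert_2\leq\lVert h\rVert_8.
\end{align*}
Let $\mathcal{O}$ be the interior of the convex hull of this disc and the point $1$. When $n=1$, the operator $T_w$ is an affine function of $w$, so it is a contraction of $L^8$ for all $w\in\mathcal{O}$. By Fubini's theorem, the same holds for every $n$.

Let $\phi$ be a conformal map from the unit disc onto $\mathcal{O}$ with $\phi(0)=0$, and let $z_0=\phi^{-1}(\rho)$. Write $T_{\phi(z)}f=\sum_jz^jh_j$. Since $\phi(0)=0$, the polynomial $h_j$ has degree at most $j$. By Cauchy's estimates, $\lVert h_j\rVert_8\leq\lVert f\rVert_8$. It suffices to take $g=\operatorname{Re}\sum_{j\leq D}z_0^jh_j$, where $|z_0|^{D+1}\leq\varepsilon(1-|z_0|)$.
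\end{proof}

A subspace $V\subseteq\F_2^n$ is \textit{$r$-wise independent} if any set of at most $r$ coordinates is linearly independent on $V$. Polynomials of degree at most $r$ then have the same mean on $V$ as on $\F_2^n$. For Gaussian variables, a stronger result than the following was proved by Kane \cite{Kan}. What matters to us is that the constants do not depend on the degree.

\begin{lem}\label{Lem_fool}
For every $d$ there is $r$ with the following property. If $V\subseteq U=\F_2^n$ is $r$-wise independent and $q$ is a real polynomial of degree at most $d$, then
\begin{align*}
\tfrac12\lVert q\rVert_{L^1(U)}\leq\lVert q\rVert_{L^1(V)}\leq2\lVert q\rVert_{L^1(U)}.
\end{align*}
\end{lem}
\begin{proof}
Unless indicated otherwise, norms are taken on $U$. Assume that $\lVert q\rVert_2=1$. By H\"older's inequality, $\lVert q\rVert_1\geq\lVert q\rVert_4^{-2}\geq3^{-d}$. The function $f=|q|^{1/2}$ satisfies $\lVert f\rVert_8\leq3^{d/4}$. For a $\rho$-correlated pair $(x,y)$, put $\Delta=q(x)-q(y)$. Then
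\begin{align*}
\lVert f-T_\rho f\rVert_8^8\leq\E\Delta^4\leq(\E\Delta^2)^{1/2}(\E\Delta^6)^{1/2}\leq\big(2(1-\rho^d)\big)^{1/2}\big(2\cdot5^{d/2}\big)^3.
\end{align*}
Let $\varepsilon\in(0,1]$. Taking $\rho$ close to $1$ and applying Lemma \ref{Lem_approx}, we find a real polynomial $g$ of degree at most $D=D(d,\varepsilon)$ with $\lVert f-g\rVert_8\leq\varepsilon$. The polynomial $h=g^4-q^2=g^4-f^4$ satisfies
\begin{align*}
\lVert h\rVert_2\leq\varepsilon\big(2\cdot3^{d/4}+1\big)^3.
\end{align*}
If $r\geq8D+4d$, each of $g^2$ and $h^2$ has the same mean on $V$ as on $U$. Moreover, $(g^2-|q|)^2\leq|h|$ pointwise. Therefore, both on $U$ and on $V$, the mean of $|q|$ is within $\lVert h\rVert_2^{1/2}$ of the mean of $g^2$. We conclude by choosing $\varepsilon$ so that $2\lVert h\rVert_2^{1/2}\leq3^{-d}/2$.
\end{proof}

\subsection{Codes with two halves}
We refer to the two factors of $\F_2^m\times\F_2^m$ as its \textit{halves}.

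\begin{prop}\label{Prop_code}
For every $k\geq2$, there exist a multiple $m$ of $k$ and a nonzero subspace $V\subset\F_2^m\times\F_2^m$ such that:
\begin{itemize}
\item[(a)] Every nonzero $v\in V$ has at least $m/4$ nonzero coordinates in each half.
\item[(b)] If $q$ is a real polynomial of degree at most $2k$ in one half, and $q'$ is a real polynomial of degree at most $2k$ in the other half, then
\begin{align*}
\dist_{L^1(V)}(q,\R)\leq4\lVert q-q'\rVert_{L^1(V)}.
\end{align*}
\end{itemize}
\end{prop}
\begin{proof}
Let $r$ be given by Lemma \ref{Lem_fool} for $d=2k$, and let $m=8kn$. Map $\F_2^n$ to $U=\F_2^{2m}$ by $2m$ independent uniformly random linear functionals, and let $V$ be the image. By Hoeffding's inequality, the probability that some nonzero vector of $\F_2^n$ has an image violating (a) is at most $2^{n+1}e^{-m/8}$. The probability that $V$ is not $r$-wise independent is at most $(2m+1)^r2^{-n}$. Both tend to $0$ as $n\to\infty$, so we may choose $V$ avoiding both events.

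On $U$ the two halves are independent, so $q-\E q'$ is a conditional expectation of $q-q'$. By Lemma \ref{Lem_fool},
\begin{align*}
\lVert q-\E q'\rVert_{L^1(V)}\leq2\lVert q-\E q'\rVert_{L^1(U)}\leq2\lVert q-q'\rVert_{L^1(U)}\leq4\lVert q-q'\rVert_{L^1(V)}.
\end{align*}
\end{proof}

\section{{\bf A sequence of covering graphs}}\label{S_graphs}

For each $k\geq2$, we now construct a $14$-regular graph $P=P_k$ with an action of a group $H=H_k$. We fix $m$ and $V$ as in Proposition \ref{Prop_code}, and mostly omit $k$ from the notation.

\subsection{The lamplighter group}
Let $\Lambda$ be the free group on $a_1,\ldots,a_k$, and let $A=\{a_1^{\pm1},\ldots,a_k^{\pm1}\}$. We view $(\lambda,a)\in\Lambda\times A$ as the half of the edge $\{\lambda,\lambda a\}$ of the Cayley tree that sits at $\lambda$. Define
\begin{align*}
N=\bigoplus_{\Lambda\times A}\F_2^m,\qquad L=N\rtimes\Lambda,
\end{align*}
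where $\Lambda$ permutes the summands by left multiplication. The edge $e=\{\lambda,\lambda a_i\}$ has halves $(\lambda,a_i)$ and $(\lambda a_i,a_i^{-1})$. Taking them in this order, we obtain a copy $N_e\subset N$ of $\F_2^m\times\F_2^m$ and a copy $V_e\subset N_e$ of $V$. The subgroup
\begin{align*}
W=\bigoplus_eV_e
\end{align*}
is normal in $L$. Let $N_*$ and $V_*$ be the sums of the $N_e$, respectively the $V_e$, over the $2k$ edges $\{1,a\}$. We call $(1,a)$ the \textit{near} half of $\{1,a\}$, and $(a,a^{-1})$ its \textit{far} half.

A \textit{sparse random vector} in $\F_2^m$ is obtained by choosing $m/k$ coordinates uniformly at random, filling them with independent uniform bits, and setting the others to $0$. Let $\nu$ be the law of the following element of $N_*$. Choose $a\in A$ uniformly. Put independent sparse random vectors on all $2k$ near halves and on the far half of $\{1,a\}$, and put $0$ elsewhere. The support of $\nu$ contains the standard basis of $N_*$.

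A character of $N_*$ is a product of signs of coordinates. We call it \textit{good at} $a$ if it involves no coordinate of the near half of $\{1,a\}$, and at most $k$ coordinates of the far half. Otherwise it is \textit{bad at} $a$.

\begin{lem}\label{Lem_noise}
For every character $\chi$ of $N_*$, the proportion of $a\in A$ at which $\chi$ is bad is at most $8\,\nu(\chi=-1)$.
\end{lem}
\begin{proof}
Let $s$ be the total number of near coordinates involved in $\chi$, and let $s_a$ be the number of those in the far half of $\{1,a\}$. Let $M$ be the average over $a$ of $\min\{1,(s+s_a)/k\}$. The proportion of bad $a$ is at most $\min\{1,s/2k\}$ plus the proportion of $a$ with $s_a>k$. Hence it is at most $2M$.

Given $a$, the randomly chosen coordinates include one involved in $\chi$ with probability at least
\begin{align*}
1-(1-1/k)^{s+s_a}\geq\tfrac12\min\{1,(s+s_a)/k\}.
\end{align*}
In that event, $\chi$ equals $-1$ with probability $1/2$. Thus $\nu(\chi=-1)\geq M/4$.
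\end{proof}

\subsection{The graph $P$}
Lubotzky, Phillips and Sarnak \cite{LPS} constructed connected bipartite $14$-regular graphs of arbitrarily large girth, with bounded ratio of diameter to girth, whose second largest eigenvalue is at most $2\sqrt{13}$. Let $G=G_k$ be any sufficiently large such graph, of girth at least $k$. We identify graphs with their vertex sets.

By K\"onig's theorem, we can partition the edges of $G$ as $E_0\sqcup E_1\sqcup E_2$, where $E_1$ and $E_2$ are perfect matchings. The Laplacian of $G$ has spectral gap $14-2\sqrt{13}>6$, and the Laplacian of a matching has norm $2$. Hence every $w:G\to\mathbb{C}$, with mean $\overline w$, satisfies
\begin{align}\label{gap}
2\sum_{u\in G}|w(u)-\overline w|^2\leq\sum_{\{u,u'\}\in E_0}|w(u)-w(u')|^2.
\end{align}
Orient the edges. Since $G$ is large, we can assign an element $c(e)\in L$ to each edge in such a way that:
\begin{itemize}
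\item On $E_0$, $c$ is trivial.
\item On $E_1$, $c$ takes values in $N_*$, all in the support of $\nu$, and each $z$ is taken at least $\nu(z)|E_1|/2$ times.
\item On $E_2$, $c$ takes the values $a_1,\ldots,a_k$, each at least once and at most $2|E_2|/k$ times.
\end{itemize}
If $e\in E_2$ goes from $u$ to $u'$, we put $a(u)=c(e)$ and $a(u')=c(e)^{-1}$. Each element of $A$ is equal to $a(u)$ for at most a proportion $2/|A|$ of the vertices $u$.

Let $X$ be the covering of $G$ with vertex set $G\times L$, in which an edge $e$ from $u$ to $u'$ lifts to edges from $(u,l)$ to $(u',lc(e))$. It is connected, because $E_0$ connects $G$ by \eqref{gap} and the values of $c$ generate $L$. The group $L$ acts on the left on $X$ and on the quotient $Y=W\backslash X$. We write $[\,\cdot\,]$ for the projection $X\to Y$, and we fix a vertex $o\in G\times\{1\}$.

Let $\mathcal{C}$ be the group of finitely supported $1$-chains on $Y$ with coefficients in $\F_3$. The vertices of $P$ are the pairs
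\begin{align*}
(x,\xi)\in X\times\mathcal{C}\quad\text{such that}\quad\partial\xi=[x]-[o].
\end{align*}
Each edge $e$ of $X$ from $x$ to $x'$ gives edges from $(x,\xi)$ to $(x',\xi+[e])$. We thus have coverings $P\to X\to Y\to G$. The group
\begin{align*}
H=\{(\zeta,l)\in\mathcal{C}\rtimes L\ \mid\ \partial\zeta=[lo]-[o]\}
\end{align*}
acts on $P$ by $(\zeta,l)(x,\xi)=(lx,\zeta+l\xi)$, simply transitively on each fibre of $P\to G$. Since $W$ acts trivially on $Y$, the map $w\mapsto(0,w)$ identifies $W$ with a normal subgroup of $H$.

The graph $P$ is connected. Indeed, $P\to Y$ is a regular covering with group $W\times Z$, where $Z\subset\mathcal{C}$ is the group of cycles. Its monodromy maps onto $W$ because $X$ is connected, and onto $Z$ because closed paths generate $Z$. These groups have exponents $2$ and $3$, so the monodromy is all of $W\times Z$.

\subsection{Coarse embeddability}

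\begin{prop}\label{Prop_CE}
The graphs $P_k$, $k\geq2$, are uniformly coarsely embeddable.
\end{prop}
\begin{proof}
Let $\mathcal{H}$ be the set of half-edges $(\lambda,a)$ such that $\lambda a$ is shorter than $\lambda$. It contains exactly one half of every edge of the tree, and at most one half-edge at every vertex. For $y\in N$, let $|y|_{\mathcal{H}}$ be the number of its nonzero coordinates that lie in $\mathcal{H}$. Consider vertices $p=(x,\xi)$ and $p'=(x',\xi')$ of $P$, and let $y,y'\in N$ be the lamp configurations of $x,x'$. Put
\begin{align*}
\delta(p,p')=|\operatorname{supp}(\xi-\xi')|+\frac km|y-y'|_{\mathcal{H}}.
\end{align*}
As a positive combination of Hamming distances, $\delta$ is a pseudometric and a CND kernel. Along an edge of $P$, the chain changes on one edge, and the lamps change in at most $2m/k$ coordinates of $\mathcal{H}$. Hence $\delta\leq3d_P$. We claim that
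\begin{align}\label{lower}
\delta\geq\min\{d_P,k/16\}.
\end{align}
Let $r=|\operatorname{supp}(\xi-\xi')|$. Since $\delta(p,p')\geq r$, we may assume that $r<k$. The support of $\xi'-\xi$ is then a forest, because $Y$ has girth at least $k$. A chain on a forest is determined by its boundary, so $\xi'-\xi$ is a simple path of length $r$ from $[x]$ to $[x']$. Its lift starting at $p$ ends at $wp'$ for some $w\in W$. If $w=0$, then $d_P(p,p')\leq r\leq\delta(p,p')$. Otherwise, Proposition \ref{Prop_code}(a) gives
\begin{align*}
k/4\leq\delta(wp',p')\leq3r+\delta(p,p')\leq4\delta(p,p').
\end{align*}
This proves \eqref{lower}.

The group $H_k$ is an extension of a free group by a solvable normal subgroup. It is therefore exact, and hence coarsely embeddable; see \cite[Chapter 5]{BO}. It acts freely and cocompactly on $P_k$, so there is a $1$-Lipschitz coarse embedding $\phi_k$ of $P_k$ into a Hilbert space. The CND kernel
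\begin{align*}
\psi_k(p,p')=\delta(p,p')+\lVert\phi_k(p)-\phi_k(p')\rVert^2
\end{align*}
is at most $3d_P+d_P^2$. Let $R>0$. If $k\geq16R$, then $\psi_k\geq R$ as soon as $d_P\geq R$, by \eqref{lower}. For the finitely many other $k$, the maps $\phi_k$ ensure that $\psi_k\geq R$ once $d_P$ is large enough.
\end{proof}

\section{{\bf Equivariant maps into $L^1$}}\label{S_rigid}

The kernel $\delta$ separates $p$ from $wp$ by at least $k/4$, for every $p\in P$ and every nonzero $w\in W$. The aim of this section is to show that no uniformly Lipschitz action on $L^1$ comes close to this.

\begin{prop}\label{Prop_rigid}
There is a constant $K$, independent of $k$, with the following property. Consider a $C$-Lipschitz affine action of $H$ on an $L^1$ space, and an equivariant $1$-Lipschitz map $f:P\to L^1$. Then there exist $p\in P$ and $w\in W\setminus\{0\}$ such that
\begin{align*}
\lVert f(wp)-f(p)\rVert\leq KC^2.
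\end{align*}
\end{prop}

\subsection{Two seminorms}
Let $p\in P$ lie over the vertex $(u,(y,\lambda))$ of $X$. We put $V_p=V_e$, where $e=\{\lambda,\lambda a(u)\}$, and we call the half of $e$ at $\lambda a(u)$ the \textit{far half} for $p$. Let $Z_p(d)$ be the space of functions on $V_p$ given by polynomials of degree at most $d$ in the far half. For a function $\varphi$ on $P$, define $\varphi_p(v)=\varphi(vp)$ for $v\in V_p$, and
\begin{align*}
B_p(\varphi)=\dist_{L^1(V_p)}(\varphi_p,Z_p(2k)),\qquad D_p(\varphi)=\dist_{L^1(V_p)}(\varphi_p,\R).
\end{align*}
These are seminorms in $\varphi_p$ that vanish on constants.

\begin{lem}\label{Lem_link}
Let $p,p'\in P$ be joined by an edge lying over $E_2$. Then $V_p=V_{p'}$, and every real $\varphi$ satisfies
\begin{align*}
D_p(\varphi)\leq5\big(B_p(\varphi)+B_{p'}(\varphi)+\lVert\varphi_p-\varphi_{p'}\rVert_1\big).
\end{align*}
\end{lem}
\begin{proof}
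The vertices $p$ and $p'$ determine the same edge of the tree, with opposite far halves. Let $q\in Z_p(2k)$ and $q'\in Z_{p'}(2k)$ be best approximations of $\varphi_p$ and $\varphi_{p'}$. The sum in brackets is at least $\lVert q-q'\rVert_1$. By Proposition \ref{Prop_code}(b), $D_p(\varphi)\leq B_p(\varphi)+4\lVert q-q'\rVert_1$.
\end{proof}

\subsection{A Poincar\'e inequality}
Let $X'$ be the subgraph of $X$ with vertex set $G\times N_*$ and with the edges lying over $E_0\cup E_1$. It is finite and connected. Let $Q$ be the subgraph of $P$ whose vertices are the $(x,\xi)$ with $x\in X'$ and $\xi$ supported on $[X']$, and whose edges lie over those of $X'$. It is a finite $13$-regular covering of $X'$. The abelian group $V_*\times Z'$ acts on it, where $Z'$ is the group of cycles supported on $[X']$. Observe that $V_p\subset V_*$ for all $p\in Q$. For $\varphi:Q\to\mathbb{C}$ and $j=1,2$, put
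\begin{align*}
\En_j(\varphi)=\frac1{|Q|}\sum_{\{p,p'\}\text{ edge of }Q}|\varphi(p)-\varphi(p')|^j.
\end{align*}
Let $\Pi_p$ be the orthogonal projection of $L^2(V_p)$ onto $Z_p(k)$, extended to complex scalars. We write $\E_{p\in Q}$ for the average over $Q$, and we set $c_0=9\cdot145$.

\begin{lem}\label{Lem_L2}
Every $\varphi:Q\to\mathbb{C}$ satisfies
\begin{align*}
\E_{p\in Q}\lVert\varphi_p-\Pi_p\varphi_p\rVert_2^2\leq c_0\,\En_2(\varphi).
\end{align*}
\end{lem}
\begin{proof}
Both sides are Hermitian forms invariant under $V_*\times Z'$. We may therefore assume that $\varphi$ transforms according to a character of this group. Let $\chi_0$ be the restriction of this character to $V_*$. If $p$ lies over $u\in G$, then $\varphi_p=\varphi(p)\chi_0$. Thus $\lVert\varphi_p-\Pi_p\varphi_p\rVert_2$ is either $0$ or $|\varphi(p)|$. It is $0$ whenever some extension of $\chi_0$ to $N_*$ is good at $a(u)$.

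Put $\tilde\varphi=\varphi^3/|\varphi|^2$, with the value $0$ where $\varphi$ vanishes. We have $|\tilde\varphi|=|\varphi|$, and $\En_2(\tilde\varphi)\leq9\En_2(\varphi)$ because $z\mapsto z^3/|z|^2$ is $3$-Lipschitz. Since $Z'$ has exponent $3$ and $V_*$ has exponent $2$, the function $\tilde\varphi$ is $Z'$-invariant and still transforms according to $\chi_0$. Hence it descends to $X'$, where it has an expansion
\begin{align*}
\tilde\varphi(u,z)=\sum_\chi w_\chi(u)\chi(z)
\end{align*}
over the characters $\chi$ of $N_*$ that extend $\chi_0$. By Parseval's identity, it suffices to show that, for every character $\chi$ of $N_*$ and every $w:G\to\mathbb{C}$,
\begin{align}\label{scalar}
\frac1{|G|}\sum_{u:\ \chi\text{ bad at }a(u)}|w(u)|^2\leq145\,\En,\quad\text{where}\quad\En=\frac1{|G|}\sum_{e=(u,u')\in E_0\cup E_1}|w(u)-\chi(c(e))w(u')|^2.
\end{align}

Let $\sigma^2$ be the variance of $w$, and let $\theta=\nu(\chi=-1)$. By \eqref{gap}, $2\sigma^2\leq\En$. At least $\theta|G|/4$ edges of $E_1$ satisfy $\chi(c(e))=-1$. We sum over these disjoint edges the inequality
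\begin{align*}
4|\overline w|^2\leq3\big(|w(u)+w(u')|^2+|w(u)-\overline w|^2+|w(u')-\overline w|^2\big),
\end{align*}
and obtain $\theta|\overline w|^2\leq3(\En+\sigma^2)\leq\frac92\En$. By Lemma \ref{Lem_noise}, $\chi$ is bad at $a(u)$ for at most a proportion $16\theta$ of the vertices. The left-hand side of \eqref{scalar} is therefore at most $2\sigma^2+32\theta|\overline w|^2\leq145\,\En$.
\end{proof}

We now pass from $L^2$ to $L^1$ by means of level sets and squaring.

\begin{lem}\label{Lem_L1}
For every $\eta>0$ and every $\varphi:Q\to\R$,
\begin{align*}
\E_{p\in Q}B_p(\varphi)\leq\eta\,\E_{p\in Q}D_p(\varphi)+\frac{c_0}\eta\,\En_1(\varphi).
\end{align*}
\end{lem}
\begin{proof}
Write $\varphi=\min\varphi+\int_{\min\varphi}^{\max\varphi}1_{\{\varphi>t\}}\,dt$. The seminorm $B_p$ is subadditive under this decomposition. Both $\En_1$ and $D_p$ are additive, the latter because the distance to the constants is attained at a median. So we may assume that $\varphi$ takes values in $\{0,1\}$, in which case $\En_1(\varphi)=\En_2(\varphi)$.

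Fix $p$, and let $h$ be whichever of $\varphi_p$ and $1-\varphi_p$ has the smaller mean. Then $\lVert h\rVert_2^2=D_p(\varphi)$. Put $g=\Pi_ph$ and $\varepsilon_p=\lVert h-g\rVert_2^2=\lVert\varphi_p-\Pi_p\varphi_p\rVert_2^2$. Since $g^2\in Z_p(2k)$ and $h=h^2$,
\begin{align*}
B_p(\varphi)\leq\lVert h^2-g^2\rVert_1\leq\lVert h-g\rVert_2\lVert h+g\rVert_2\leq2\sqrt{\varepsilon_pD_p(\varphi)}\leq\eta D_p(\varphi)+\varepsilon_p/\eta.
\end{align*}
It remains to average over $p$ and apply Lemma \ref{Lem_L2}.
\end{proof}

\subsection{Proof of Proposition \ref{Prop_rigid}}
Define $B_p(f)$ and $D_p(f)$ by applying \eqref{def_BF} to the map $v\mapsto f(vp)$. Let $h\in H$. Conjugation by $h$ acts on $W$ through the image of $h$ in $\Lambda$. It therefore carries $V_p$ onto $V_{hp}$, matching the coordinates of the far halves. Moreover, $f(hvh^{-1}\cdot hp)=h\cdot f(vp)$. By Lemma \ref{Lem_reg},
\begin{align}\label{quasi_inv}
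B_{hp}(f)\leq CB_p(f),\qquad D_{hp}(f)\leq CD_p(f).
\end{align}
For $u\in G$, let $B(u)$ and $D(u)$ be the suprema of $B_p(f)$ and $D_p(f)$ over all $p\in P$ lying over $u$. These are finite by \eqref{quasi_inv}. Let $\overline B$ and $\overline D$ be their averages over $G$.

We apply Lemma \ref{Lem_link} to $\varphi=f(\cdot)(\omega)$ and integrate in $\omega$. Since $vp$ and $vp'$ are adjacent for every $v\in V_p$, we get $D(u)\leq5(B(u)+B(u')+1)$ whenever $\{u,u'\}\in E_2$. Thus
\begin{align*}
\overline D\leq10\overline B+5.
\end{align*}
Next we integrate Lemma \ref{Lem_L1}, with $\eta=1/(20C)$. The integral of $\En_1$ is at most $13/2$. By \eqref{quasi_inv}, $B(u)\leq CB_p(f)$ for every $p$ over $u$. Since all fibres of $Q\to G$ have the same size,
\begin{align*}
\overline B\leq C\,\E_{p\in Q}B_p(f)\leq C\big(\eta\overline D+7c_0/\eta\big)=\overline D/20+140c_0C^2.
\end{align*}
Combining the two estimates gives $\overline D\leq(2800c_0+10)C^2$.

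Choose $p$ with $D_p(f)\leq\overline D$. The average of $\lVert f(vp)-f(v'p)\rVert$ over $v,v'\in V_p$ is at most $2\overline D$, and at least half of these pairs have $v\neq v'$. So one such pair satisfies $\lVert f(vp)-f(v'p)\rVert\leq4\overline D$. The vertex $v'p$ and the element $w=v-v'$ are as required. \qed

\section{{\bf Graphical small cancellation groups}}\label{S_SC}

Here we prove Theorem \ref{Thm_SC}. We sort the elements of the group according to where their geodesics to the identity pass, some distance back. This is the usual strategy for hyperbolic groups, and Sledd \cite{Sle} used it for classical small cancellation groups.

\subsection{Pieces and relators}
A \textit{labelling} of a graph $\Theta$ by a set $S$ assigns to each edge an orientation and an element of $S$. It is \textit{reduced} if non-backtracking paths carry reduced words. The group defined by $\Theta$ is
\begin{align*}
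\Gamma=\langle S\mid\text{labels of closed paths in }\Theta\rangle.
\end{align*}
A non-backtracking path is a \textit{piece} if it has the same label as another path, and no label-preserving automorphism of $\Theta$ takes one to the other. For the rest of this section, $\Theta$ is as in Theorem \ref{Thm_SC}. In particular, it satisfies the $Gr'(1/6)$ condition. We will use the following facts; see \cite[Lemma 2.13]{Gru} and \cite[\S 2.3 and Lemma 2.15]{GS}.

\begin{lem}[Gruber, Gruber--Sisto]\label{Lem_GS}
Every label-preserving map from a component of $\Theta$ to the Cayley graph of $\Gamma$ is an isometric embedding with convex image. Every closed path in the Cayley graph bounds a van Kampen diagram whose faces are labelled by simple closed paths of $\Theta$ and whose interior arcs are pieces.
\end{lem}

We call these images \textit{relators}, and we write $g(R)$ for the girth of a relator $R$. A segment common to two distinct relators is a piece. Hence
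\begin{align}\label{overlap}
R\neq R'\implies R\cap R'\text{ contains no geodesic of length }\tfrac1{100}\min\{g(R),g(R')\}.
\end{align}

\subsection{Geodesics}
The next lemma is a weak form of Strebel's description of geodesic triangles \cite{Str}, and it is proved by his method.

\begin{lem}\label{Lem_triangle}
Let $\alpha,\beta,\gamma$ be the sides of a geodesic triangle, and let $e$ be an edge of $\gamma$ that is not on $\alpha\cup\beta$. Then $e$ belongs to a simple cycle $\Pi$, contained in a relator, at least $9/10$ of whose edges lie on $\alpha\cup\beta\cup\gamma$.
\end{lem}
\begin{proof}
Take the largest segment of $\gamma$ that contains $e$ and whose interior misses $\alpha\cup\beta$. Its endpoints are joined by a simple path made of at most one segment of $\alpha$ and one of $\beta$. This gives a simple closed path through $e$ with at most three corners. The diagram provided by Lemma \ref{Lem_GS} is a disc, and its faces map onto simple cycles in relators. We may assume that there are at least two faces.

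Let $\mathrm{ext}(\Pi)$ and $\mathrm{int}(\Pi)$ be the numbers of maximal exterior and interior arcs of a face $\Pi$. After erasing the vertices of degree $2$, Euler's formula yields
\begin{align*}
\sum_\Pi\big(6-2\,\mathrm{ext}(\Pi)-\mathrm{int}(\Pi)\big)=6+2\sum_v(\deg v-3)\geq6.
\end{align*}
At most three faces have a single exterior arc with a corner in its interior, and each of these contributes at most $3$. Every other face contributes at most $0$. Indeed, if $\mathrm{ext}=0$, then $\mathrm{int}>100$. If $\mathrm{ext}=1$, the exterior arc is geodesic, so it makes up at most half of the face, and $\mathrm{int}>50$. If $\mathrm{ext}\geq2$, then $\mathrm{int}\geq\mathrm{ext}$.

It follows that every term of the sum is at least $-3$. Thus every face has at most $9$ interior arcs, and these make up less than $9/100$ of its length. Take the face containing $e$.
\end{proof}

Notice that at most half of the edges of a cycle can lie on a single geodesic. We parametrise geodesics by real arc length. For a geodesic $\gamma$ and a relator $R$, the set
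\begin{align*}
I(R,\gamma)=\{t\ \mid\ \gamma(t)\in R\}
\end{align*}
is an interval, by convexity. We say that $R$ is \textit{long for} $\gamma$ if its length $|I(R,\gamma)|$ is at least $g(R)/4$.

\begin{lem}\label{Lem_gate}
Let $\gamma$ be a geodesic ending at $x$, and let $y$ be its last vertex in a relator $R$. Then $d(y,x)\leq3d(x,R)$.
\end{lem}
\begin{proof}
We may assume that $y\neq x$. Let $\alpha$ be a shortest path from $x$ to $R$, and let $\beta\subset R$ be a geodesic from its endpoint to $y$. The edge $e$ of $\gamma$ that follows $y$ is not in $R$. If it lies on $\alpha$, we are done. Otherwise, Lemma \ref{Lem_triangle} gives a cycle $\Pi\ni e$ in a relator $R'\neq R$. By convexity and \eqref{overlap}, fewer than $|\Pi|/100$ of its edges lie on $\beta$. Hence at least $0.39|\Pi|$ of them lie on $\alpha$. Consequently, $d(y,x)\leq|\Pi|/2+|\alpha|\leq3|\alpha|$.
\end{proof}

\begin{lem}\label{Lem_two}
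Let $\rho\geq1$, and let $\gamma,\gamma'$ be geodesics from $1$ to $x,x'\in\Gamma$, where $d(x,x')\leq\rho$.
\begin{itemize}
\item[(a)] If $t\leq|x|-6\rho$ and $\gamma(t)\neq\gamma'(t)$, then $\gamma'(t)$ lies in a relator that is long for both $\gamma$ and $\gamma'$.
\item[(b)] If $R$ is long for $\gamma'$ and contains $\gamma'(\ell)$ for some $\ell\leq|x|-40\rho$, then $|I(R,\gamma)|\geq g(R)/15$.
\end{itemize}
\end{lem}
\begin{proof}
(a) Let $\alpha$ be a geodesic from $x$ to $x'$. An edge of $\gamma'$ containing $\gamma'(t)$ is on neither $\gamma$ nor $\alpha$, so it belongs to a cycle $\Pi$ as in Lemma \ref{Lem_triangle}. If $\Pi$ meets $\alpha$, then $|\Pi|\geq10\rho$. In any case, at most $|\Pi|/10$ of its edges lie on $\alpha$. Therefore at least $3|\Pi|/10$ of them lie on each of $\gamma$ and $\gamma'$.

(b) Let $J=I(R,\gamma')\cap[0,|x|-6\rho]$. If this truncation removes anything, it removes a length of at most $7\rho$ and keeps at least $34\rho$. Hence $|J|\geq g(R)/5$. If $\gamma$ and $\gamma'$ agree on the middle third of $J$, we are done. Otherwise, (a) gives a relator $R'$, long for both geodesics, such that $I(R',\gamma')$ meets that middle third. Then
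\begin{align*}
|I(R',\gamma')\cap J|\geq\min\{g(R')/4,\,g(R)/15\}.
\end{align*}
By \eqref{overlap}, $R=R'$, so $R$ is long for $\gamma$.
\end{proof}

\subsection{Proof of Theorem \ref{Thm_SC}}
We use the gluing theorem of \cite[Theorem 3.2]{DG}, stated here for graphs.

\begin{thm}[Dadarlat--Guentner]\label{Thm_DG}
A connected graph is coarsely embeddable provided that, for every $\varepsilon>0$, it has a partition of unity $(\phi_i)$ whose supports are uniformly coarsely embeddable, and such that $\sum_i|\phi_i(x)-\phi_i(y)|\leq\varepsilon$ for all adjacent $x,y$.
\end{thm}

Fix an integer $\rho\geq2$ and, for each $y\in\Gamma$, a geodesic $\gamma_y$ from $1$ to $y$. We attach to $y$ a \textit{mark} $M(y)$, which is either a vertex or a relator. If $|y|<41\rho$, the mark is the vertex $1$. Otherwise, put $\ell(y)=\rho\lfloor|y|/\rho\rfloor-41\rho$. If some relator through $\gamma_y(\ell(y))$ is long for $\gamma_y$, let $M(y)$ be one of them. If there is none, let $M(y)=\gamma_y(\ell(y))$. In all cases, $d(y,M(y))\leq42\rho$.

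We claim that the points $y$ in the ball of radius $\rho$ around any $x$ have at most $134\rho$ different marks. The function $\ell$ takes at most three values on this ball, and all of them are at most $|x|-40\rho$. If $M(y)$ is a vertex other than $1$, it equals $\gamma_x(\ell(y))$, by Lemma \ref{Lem_two}(a). This accounts for at most four marks.

If $M(y)=R$ is a relator, then $|I(R,\gamma_x)|\geq g(R)/15$, by Lemma \ref{Lem_two}(b). By Lemma \ref{Lem_gate}, the last vertex of $\gamma_x$ in $R$ is within $129\rho$ of $x$. Two such relators with the same last vertex have nested intervals, so they coincide by \eqref{overlap}. This accounts for at most $129\rho+1$ marks, and the claim follows.

Let $F_j(x)$ be the set of marks of the points within distance $j$ of $x$. Let $\mu_x$ be the average, over $1\leq j\leq\rho-1$, of the uniform probability measures on $F_j(x)$. If $x$ and $y$ are adjacent, both $F_j(x)$ and $F_j(y)$ lie between $F_{j-1}(x)$ and $F_{j+1}(x)$. Therefore
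\begin{align*}
\sum_M|\mu_x(M)-\mu_y(M)|\leq\frac2{\rho-1}\sum_{j=1}^{\rho-1}\log\frac{|F_{j+1}(x)|}{|F_{j-1}(x)|}\leq\frac{4\log(134\rho)}{\rho-1},
\end{align*}
which tends to $0$ as $\rho\to\infty$. The functions $\phi_M(x)=\mu_x(M)$ form a partition of unity, and $\phi_M$ is supported in the $43\rho$-neighbourhood of $M$. For fixed $\rho$, these neighbourhoods are uniformly coarsely embeddable, because the relators are isometric copies of the components of $\Theta$. Theorem \ref{Thm_DG} finishes the proof. \qed

\section{{\bf Construction of the group}}\label{S_group}

The last ingredient is the labelling theorem of \cite{Osa}; see also \cite{EG}.

\begin{thm}[Osajda]\label{Thm_Osa}
Let $\lambda\in(0,1/6]$, and let $(G_k)$ be finite connected graphs with uniformly bounded degrees and uniformly bounded ratio of diameter to girth. Assume that
\begin{align*}
1<\lfloor\lambda\girth(G_k)\rfloor<\lfloor\lambda\girth(G_{k+1})\rfloor
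\end{align*}
for all $k$. Then $\bigsqcup_kG_k$ has a reduced labelling by a finite set such that, for every $k$, a non-backtracking path in $G_k$ of length at least $\lambda\girth(G_k)$ shares its label with no other path.
\end{thm}

\begin{proof}[Proof of Theorem \ref{Thm_main}]
In Section \ref{S_graphs}, we were free to take $G_k$ as large as we wished. We choose these graphs so that Theorem \ref{Thm_Osa} applies with $\lambda=1/100$, and we pull the labelling back to $\Theta=\bigsqcup_kP_k$.

Consider a non-backtracking path in $P_k$ of length at least $\girth(G_k)/100$. Any path in $\Theta$ with the same label has the same projection to $G_k$. The two paths thus differ by an element of $H_k$, which preserves the labelling. Hence pieces in $P_k$ are shorter than $\girth(G_k)/100\leq\girth(P_k)/100$. Let $\Gamma$ be the group defined by $\Theta$, and let $S$ consist of the labels and their inverses. By Proposition \ref{Prop_CE} and Theorem \ref{Thm_SC}, $\Gamma$ is coarsely embeddable.

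Fix label-preserving maps $\iota_k$ from $P_k$ to the Cayley graph of $\Gamma$. They are isometric embeddings, by Lemma \ref{Lem_GS}. For $h\in H_k$, the map $\iota_k\circ h$ also preserves labels, so it equals $\theta_k(h)\iota_k$ for a unique $\theta_k(h)\in\Gamma$. This defines a homomorphism $\theta_k:H_k\to\Gamma$.

Now let $\sigma$ be a $C$-Lipschitz affine action of $\Gamma$ on an $L^1$ space, with cocycle $b$, and let $\beta=\max_{s\in S}\lVert b(s)\rVert$. We may assume that $\beta>0$, since otherwise $b=0$. The map $b\circ\iota_k$ is $C\beta$-Lipschitz, and it is equivariant for the action $\sigma\circ\theta_k$. After rescaling, Proposition \ref{Prop_rigid} provides vertices $p_k\neq p_k'$ in the same fibre of $P_k\to G_k$ such that
\begin{align*}
\lVert b(\iota_k(p_k'))-b(\iota_k(p_k))\rVert\leq KC^3\beta.
\end{align*}
Put $s_k=\iota_k(p_k)^{-1}\iota_k(p_k')$. Applying $\sigma(\iota_k(p_k))^{-1}$ to both points, we obtain $\lVert b(s_k)\rVert\leq KC^4\beta$. On the other hand,
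\begin{align*}
|s_k|=d_{P_k}(p_k,p_k')\geq\girth(G_k)\geq k,
\end{align*}
so $s_k\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor}]
(a) A proper uniformly Lipschitz affine action on $E$ extends to one on $E^{**}$, with linear part $\pi^{**}$ and the same cocycle. If $E^{**}\oplus F$ is isomorphic to an $L^1$ space, we let $\Gamma$ act trivially on $F$ and contradict Theorem \ref{Thm_main}. The hypothesis is satisfied by all $\mathcal{L}_1$-spaces \cite{LP}. It is also satisfied by complemented subspaces of $L^1$, since the bidual of an $L^1$ space is an $L^1$ space.

(b) The group $\operatorname{SL}(3,\mathbb{Z})$ is exact \cite[Chapter 5]{BO}, so the product is coarsely embeddable. For $p=1$, restrict the action to $\Gamma$. For $1<p<\infty$, restrict it to $\operatorname{SL}(3,\mathbb{Z})$, whose uniformly Lipschitz affine actions on uniformly convex spaces have fixed points \cite{Opp, dLdlS}.
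\end{proof}

\end{document}
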